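\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathcal X}
\newcommand{\Dom}{\mathcal D}
\newcommand{\Res}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\tc}{t_{\mathrm c}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\flow}[1]{\Phi^\mu_{#1}}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
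\renewcommand{\Im}{\operatorname{Im}}

\title[Stretched exponential cascades for the half-wave equation]
{Stretched Exponential Cascades for the Cubic Nonlinear Half-Wave Equation on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that smooth solutions of the cubic nonlinear half-wave equation on the
real line can grow faster than every power of time.  In the defocusing case,
and in the focusing case below the ground-state mass, a dense set of data in
$H^\infty(\R)$ satisfies
$\|u(t)\|_{H^s}\geq\exp\bigl(c(s-\frac12)t^{1/12}\bigr)$ for every $s>\frac12$
and all large $t$.  A dense $G_\delta$ set of data reaches this rate along a
sequence of times.  The growth comes from the simultaneous collision of many
Szeg\H{o} solitons, which we arrange for the full half-wave flow by a
fixed-point argument in the spectral coordinates of a Hankel operator.
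\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The conservation laws of a Hamiltonian equation usually control one Sobolev
norm.  They leave open whether the higher norms can grow, and how fast.
Bourgain obtained polynomial upper bounds for several dispersive equations
\cite{Bourgain}.  Unbounded orbits were found by Hani for a family of cubic
equations on the two-torus \cite{Hani}, by
Hani--Pausader--Tzvetkov--Visciglia for the cubic NLS on product spaces
\cite{HPTV}, and recently by Chen for the cubic NLS on the square torus
\cite{ChenNLS}.

Much more is known for the cubic Szeg\H{o} equation
$i\partial_tv=\Pi(|v|^2v)$, where $\Pi$ is the projection onto nonnegative
frequencies.  G\'erard and Grellier discovered its Lax pair \cite{GG10} and
proved that generic smooth solutions on the circle are not polynomially
bounded \cite{GG17}.  On the line, Pocovnicu constructed action-angle
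coordinates for generic rational solutions and found an orbit with polynomial
growth \cite{PoTW,PoExplicit}.  G\'erard and Pushnitski showed that unbounded
orbits are generic \cite{GP}.  The Szeg\H{o} equation approximates small
solutions of the half-wave equation, but the approximation theorems of
\cite{GG12,PoApprox} stop at a logarithmic multiple of the nonlinear time scale.

For the defocusing half-wave equation on the circle, Thirouin proved an upper
bound $e^{Ct^2}$ and asked whether a smooth solution can fail to be
polynomially bounded \cite{Thirouin}.  On the line,
G\'erard--Lenzmann--Pocovnicu--Rapha\"el constructed a focusing two-soliton
whose $H^1$ norm becomes large and then saturates \cite{GLPR}.  They quote
$e^{O(t^2)}$ as the known upper bound, and ask whether unbounded orbits exist,
which rates are possible, and what is generic.

The first unbounded orbits on the line are due to Chen \cite{Chen}.  In the
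focusing case, for $\half<s\leq1$, he found a dense set of subthreshold $H^s$
data with
\begin{equation}\label{eq:chen1}
 \lim_{t\to\infty}t^{-\kappa}\norm{u(t)}_{H^s}=\infty,
 \qquad \kappa<\frac{2s(2s-1)}{4s-1}\leq\frac23 .
\end{equation}
For both signs he proved that generic smooth data satisfy
\begin{equation}\label{eq:chen2}
 \limsup_{t\to\infty}\,(\log t)^{-\gamma}\norm{u(t)}_{H^s}=\infty,
 \qquad s>\half,\quad \gamma<\frac{2s-1}{4s-1}.
\end{equation}
On the circle he constructed defocusing solutions which grow exponentially in
$H^s$ for $\half<s<\frac32$; these have limited regularity \cite{ChenTorus}.

We consider
\begin{equation}\label{eq:hw}
 i\partial_tu-|D|u=\mu|u|^2u,\qquad (t,x)\in\R\times\R,\qquad\mu\in\{+1,-1\},
\end{equation}
where $D=-i\partial_x$ and the Fourier transform is unitary.  The sign
$\mu=+1$ is defocusing and $\mu=-1$ is focusing.  The flow $\flow t$ conserves
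the mass $\norm u_2^2$, the momentum $\int\bar uDu$, and the energy
$\frac12\norm u_{\dot H^{1/2}}^2+\frac\mu4\norm u_4^4$.  It has the scaling
symmetry
\begin{equation}\label{eq:scale}
 S_\lambda f(x)=\lambda^{1/2}f(\lambda x),\qquad
 \flow tS_\lambda=S_\lambda\flow{\lambda t}.
\end{equation}
Let $Q$ be the ground state of $|D|Q+Q=Q^3$, and give $H^\infty=\bigcap_kH^k$
its Fr\'echet topology.  For $\half<r\leq\infty$, put
\[
 \X^+_r=H^r(\R),\qquad \X^-_r=\{f\in H^r(\R):\norm f_2<\norm Q_2\}.
\]
The flow is global and continuous on $\X^\mu_r$; see \cite{KLR,GLPR,CP}.  In
the focusing case this rests on the sharp inequality
\begin{equation}\label{eq:GN}
 \norm f_4^4\leq2\norm Q_2^{-2}\norm f_2^2\norm f_{\dot H^{1/2}}^2 .
\end{equation}

We measure high frequencies through the Wiener norm and its tail,
\[
 \norm f_W=\int_\R|\widehat f|\dd\xi,\qquad
 \omega_R(f)=\int_{|\xi|>R}|\widehat f|\dd\xi .
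\]
For $R\geq1$ and $s>\half$, the Cauchy--Schwarz inequality gives
\begin{align}
 \norm f_\infty\leq\norm f_W
 &\leq\sqrt{2/R}\,\norm f_2+2\sqrt{\log R}\,\norm f_{\dot H^{1/2}}+\omega_R(f),
 \label{eq:split}\\
 \omega_R(f)&\leq(s-\half)^{-1/2}R^{1/2-s}\norm f_{H^s}.\label{eq:tail}
\end{align}
The letters $c,C$ denote positive absolute constants.  A subscript indicates
dependence on a parameter.

\subsection{Results and ideas}

Our first result holds for both signs, for smooth data, in all Sobolev spaces
above the energy space, and at all large times.

\begin{theorem}[Dense stretched exponential cascades]\label{thm:limit}
There is an absolute constant $c_*>0$ such that, for either sign $\mu$, the set
of $f\in\X^\mu_\infty$ satisfying
\begin{equation}\label{eq:main}
 \liminf_{t\to\infty}\frac{\log\norm{\flow tf}_{H^s}}{t^{1/12}}
 \geq c_*(s-\half)\qquad\text{for every }s>\half
\end{equation}
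is dense in $\X^\mu_\infty$.  It is therefore dense in $\X^\mu_r$ for every
$r>\half$.
\end{theorem}

Along a sequence of times, this rate is generic.

\begin{theorem}[Generic stretched exponential cascades]\label{thm:generic}
Let $\half<r\leq\infty$.  For either sign $\mu$, the set of $f\in\X^\mu_r$
satisfying
\[
 \limsup_{t\to\infty}\frac{\log\norm{\flow tf}_{H^s}}{t^{1/12}}
 \geq c_*(s-\half)\qquad\text{for every real }s\in(\half,r]
\]
is a dense $G_\delta$ subset of $\X^\mu_r$.
\end{theorem}

Thus the limit \eqref{eq:chen1} holds for every $\kappa$ and every $s>\half$,
for both signs, and with one smooth datum.  The logarithm in \eqref{eq:chen2}
can be replaced by a stretched exponential.  In particular, Thirouin's question
has a positive answer on the line.

We do not determine the optimal exponent, and there is no reason to expect it
to be $1/12$; see Remark~\ref{rem:finite} for a larger value at finite
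regularity.  The gap to the upper bound $e^{Ct^2}$ is now only in the power of
$t$.  As in \cite{Chen}, the data are not shown to lie in the Schwartz class.
We also do not know whether \eqref{eq:main} itself is generic.

The earlier constructions on the line use two solitons.  We use $m$ Szeg\H{o}
solitons with distinct amplitudes and velocities, and let $m\to\infty$.  They
start far apart, so the datum is smooth.  If they reach one point at the same
time and with the same phase, they create frequencies of size $e^{cm}$.  The
time needed for this is polynomial in $m$.

The difficulty is that the collision is exponentially narrow, while the error
between the half-wave and Szeg\H{o} equations is only polynomially small.  We
therefore do not compare the two solutions in a Sobolev norm.  We follow only
the phases and positions attached to the $m$ largest singular values of a
Hankel operator.  These coordinates are polynomially stable even during the
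collision.  Brouwer's theorem then gives a half-wave solution for which they
are \emph{exactly} aligned.  Finally, we show that exact alignment forces
exponentially high frequencies, even in the presence of infinitely many smaller
singular values.

Several ingredients come from earlier work.  The spectral coordinates, their
unforced evolution, and the matrix formula in Lemma~\ref{lem:data} go back to
Pocovnicu \cite{PoExplicit} and G\'erard--Pushnitski \cite{GP}; see also
\cite{GG26}.  Realizing a Hankel operator through a Lyapunov equation is
classical \cite{MPT}.  G\'erard and Grellier discovered on the circle that
closely spaced singular values can produce very high frequencies
\cite{GG17,GG19}.  They also used the difference of energy and momentum to
control negative frequencies \cite{GG12}.  Topological shooting is familiar
from multi-soliton constructions such as \cite{CMM}.  The gluing of distant
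packets on consecutive time windows is Chen's \cite{Chen}, and is related to
the pasting argument of Hani \cite{Hani}.  The new points are the collision
criterion of Lemma~\ref{lem:criterion} and its use for a nonintegrable flow in
Proposition~\ref{prop:collision}.

\subsection{Organization of the paper}
Section~\ref{sec:decoupling} recalls the decoupling of distant packets.
Section~\ref{sec:hankel} contains three lemmas on Hankel operators.
Section~\ref{sec:construction} constructs the colliding packets and proves both
theorems.

\section{Finite-time decoupling}\label{sec:decoupling}

Write $\tau_yf(x)=f(x-y)$.  The following is a form of
\cite[Lemmas~2.1 and~2.2]{Chen} which is uniform in the Sobolev index.

\begin{lemma}[Distant packets]\label{lem:decouple}
Let $f,g\in H^\infty$, with $\norm f_2+\norm g_2<\norm Q_2$ if $\mu=-1$.  Let
$T,\eps>0$ and $k\in\N$.  If $|y|$ is large enough, then
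\[
 \norm{\flow t(f+\tau_yg)}_{H^s}\geq
 \max\{\norm{\flow tf}_{H^s},\norm{\flow tg}_{H^s}\}-\eps
 \qquad(0\leq t\leq T,\ 0\leq s\leq k).
\]
\end{lemma}

\begin{proof}
The function $w_y=\flow tf+\tau_y\flow tg$ is bounded in $C([0,T];H^k)$
uniformly in $y$.  It solves \eqref{eq:hw} up to a sum of products, each
containing a translated and an untranslated factor.  For fixed factors such a
product tends to zero in the algebra $H^k$ as $|y|\to\infty$, by density of
$C_c^\infty$.  The convergence is uniform in $t$ because orbit segments are
compact.  Gronwall's inequality and a continuity argument give
$\flow t(f+\tau_yg)-w_y\to0$ in $C([0,T];H^k)$.

The functions $\langle D\rangle^{2s}\flow tf$ and $\flow tg$, with
$(s,t)\in[0,k]\times[0,T]$, form compact subsets of $L^2$, and $\tau_y$ tends
weakly to zero.  Hence the $H^s$ inner product of the two terms of $w_y$ tends
to zero uniformly in $(s,t)$.
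\end{proof}

\section{Hankel operator tools}\label{sec:hankel}

\subsection{Spectral coordinates}

Let $L^2_+=\Pi L^2$ and $L^2_-=(I-\Pi)L^2$.  We use both inner products
$\ip gh=\int g\bar h$ and $(g,h)=\Re\ip gh$.  For $b\in L^\infty$, the Hankel
and Toeplitz operators on $L^2_+$ are
\[
 H_bh=\Pi(b\bar h),\qquad T_bh=\Pi(bh).
\]
The operator $H_b$ is antilinear, has norm at most $\norm b_\infty$, and
satisfies $\ip{H_bg}h=\ip{H_bh}g$.  It is therefore self-adjoint on the real
Hilbert space $(L^2_+,(\cdot,\cdot))$.

Let $Y$ be the space with norm
\[
 \norm u_Y^2=\int_{\R\setminus\{0\}}(1+\xi^2)
 \bigl(|\widehat u|^2+|\widehat u\,'|^2\bigr)\dd\xi,
\]
where the derivative is taken on each half-line separately.  Equivalently,
$u\in H^1$ and $xu\in\C+H^1$.  Put $Y_+=\Pi Y$ and
$\Dom=\{h\in L^2_+:\widehat h\in H^1(0,\infty)\}$.  For $v\in Y_+$,
\begin{equation}\label{eq:kernel}
 \widehat{H_vh}(\xi)=\frac1{\sqrt{2\pi}}\int_0^\infty
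 \widehat v(\xi+\zeta)\overline{\widehat h(\zeta)}\dd\zeta,\qquad\xi>0 .
\end{equation}
This kernel and its $\xi$-derivative are square integrable.  Thus $H_v$ is
compact, and $(v,h)\mapsto H_vh$ is bounded from $Y_+\times L^2_+$ to $\Dom$.

For $h\in\Dom$, write $\widehat h(0)$ for the limit from the right and define
$Xh\in L^2_+$ by $\widehat{Xh}=i\widehat h\,'$ on $(0,\infty)$.  For
$g,h\in\Dom$ and $b\in L^2\cap L^\infty$, we have $T_bh\in\Dom$, and
integration by parts in the frequency variable gives
\begin{gather}
 xh=Xh+\frac{i\widehat h(0)}{\sqrt{2\pi}},\qquad
 \ip{Xg}h-\ip g{Xh}=-i\widehat g(0)\overline{\widehat h(0)},\label{eq:X1}\\
 XH_vh=H_vXh-\frac{i\overline{\widehat h(0)}}{\sqrt{2\pi}}\,v,\qquad
 XT_bh=T_bXh+\frac{i\widehat h(0)}{\sqrt{2\pi}}\,\Pi b .\label{eq:X2}
\end{gather}

Fix $v\in Y_+$ and write $H=H_v$.  Let $\sigma_1\geq\sigma_2\geq\dots\geq0$ be
its singular values, that is, the square roots of the eigenvalues of the
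complex-linear operator $H^2$.  Since $H(ih)=-iHh$, the nonzero eigenvalues of
$H$ on the real Hilbert space are the numbers $\pm\sigma_j$ with $\sigma_j>0$.
If $\sigma_j>0$ is simple, there is a unit vector $\psi_j\in\Dom$, unique up to
sign, with $H\psi_j=\sigma_j\psi_j$.  We define
\[
 \beta_j=\widehat{\psi_j}(0)\in\C,\qquad q_j=(X\psi_j,\psi_j)\in\R .
\]
One may think of $\sigma_j$, $\arg\beta_j$ and $q_j$ as the amplitude, phase
and position of the $j$th soliton.

We drop the index $j$ for the rest of this subsection.  Formula
\eqref{eq:kernel} at $\xi=0$, the symmetry of $H$, and \eqref{eq:X2} give
\begin{equation}\label{eq:basic}
 \ip v\psi=\sqrt{2\pi}\,\sigma\beta,\qquad
 \ip{Hv}\psi=\sqrt{2\pi}\,\sigma^2\bar\beta,\qquad
 (\sigma-H)X\psi=-\frac{i\bar\beta}{\sqrt{2\pi}}\,v .
\end{equation}
Let $\Res$ be the inverse of $\sigma-H$ on the real orthogonal complement of
$\psi$, extended by zero on $\R\psi$.  It is self-adjoint for $(\cdot,\cdot)$.
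Put
\[
 \rho=\max_{a\in\C,\ |a|=1}\norm{\Res(av)}_2 .
\]

\begin{lemma}[Forced Szeg\H{o} flow]\label{lem:forced}
Let $v\in C^1([0,t_0];Y_+)$ and $G\in C([0,t_0];H^1)$ satisfy
\[
 i\partial_tv=\mu\Pi(|v|^2v+G).
\]
Then every singular value obeys
$|\sigma(t)-\sigma(0)|\leq\int_0^t\norm G_\infty\dd t'$.  If $\sigma$ stays
positive and simple, then $\psi$ can be chosen in $C^1([0,t_0];\Dom)$, and
\begin{gather}
 \dot\beta=-\frac{i\mu}2\sigma^2\beta+\gamma,\qquad
 \sigma|\gamma|\leq\norm G_2+(\rho+|\beta|)\norm G_\infty,\label{eq:beta}\\
 \bigl|\dot q-\mu\sigma^2|\beta|^2\bigr|\leq
 |\beta|\bigl(|\gamma|+\rho\norm\Res\norm G_\infty\bigr).\label{eq:q}
\end{gather}
\end{lemma}

\begin{proof}
Write $\mathsf T=T_{|v|^2}$.  The Lax identity
$H_{\Pi(|v|^2v)}=\mathsf TH+H\mathsf T-H^3$ of \cite{GG10,PoTW} gives
\[
 \dot H=[B,H]-i\mu H_G,\qquad B=-i\mu\mathsf T+\frac{i\mu}2H^2 .
\]
The operator $B$ is bounded and skew-adjoint, so the solution of $\dot V=BV$,
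$V(0)=I$, is unitary.  The derivative of $V^*HV$ has norm at most
$\norm G_\infty$.  The first assertion follows from the min-max principle.

A simple eigenvalue of the $C^1$ family $H(t)$ has a unit eigenvector which is
$C^1$ in $L^2_+$.  It is $C^1$ in $\Dom$ because $\psi=\sigma^{-1}H\psi$.  Put
$\chi=\dot\psi-B\psi\in\Dom$, so that $(\chi,\psi)=0$.  Differentiating
$H\psi=\sigma\psi$ gives $(\sigma-H)\chi=-i\mu H_G\psi-\dot\sigma\psi$.  Hence
\begin{equation}\label{eq:chi}
 |\dot\sigma|\leq\norm G_\infty,\qquad\chi=\Res(-i\mu H_G\psi).
\end{equation}

Define $\gamma$ by the equality in \eqref{eq:beta}, and differentiate the first
identity in \eqref{eq:basic}.  The two terms containing $\mathsf T$ cancel,
leaving
\[
 \sqrt{2\pi}\,(\dot\sigma\beta+\sigma\gamma)=-i\mu\ip G\psi+\ip v\chi .
\]
By \eqref{eq:chi} and the self-adjointness of $\Res$, we have
$|\ip v\chi|=\max_{|a|=1}(av,\chi)\leq\rho\norm G_\infty$.  This proves
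\eqref{eq:beta}.

Next, $\dot q=\ell(B\psi)+\ell(\chi)$, where $\ell(h)=(Xh,\psi)+(X\psi,h)$.  We
have $\ell(i\psi)=0$.  Since $\Pi(|v|^2)=Hv$, identities \eqref{eq:X2} and
\eqref{eq:basic} give
\[
 \ell(-i\mathsf T\psi)=\Re\bigl(-i\ip{(X\mathsf T-\mathsf TX)\psi}\psi\bigr)
 =\Re\frac{\beta\ip{Hv}\psi}{\sqrt{2\pi}}=\sigma^2|\beta|^2 .
\]
Thus $\ell(B\psi)=\mu\sigma^2|\beta|^2$.  Moreover,
$\widehat{\mathsf T\psi}(0)=(2\pi)^{-1/2}\ip\psi{Hv}=\sigma^2\beta$, so
$\widehat\chi(0)=\gamma$.  By \eqref{eq:X1} and $(\chi,\psi)=0$,
\[
 \ell(\chi)=2(X\psi-q\psi,\chi)+\Im(\gamma\bar\beta).
\]
The last identity in \eqref{eq:basic} shows that
$\norm{X\psi-q\psi}_2\leq\rho|\beta|/\sqrt{2\pi}$.  Together with
\eqref{eq:chi}, this proves \eqref{eq:q}.
\end{proof}

\subsection{Aligned coordinates force high frequencies}

The next lemma requires no information on the small singular values beyond an
upper bound.

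\begin{lemma}[Collision criterion]\label{lem:criterion}
Let $v\in Y_+\cap H^2$.  Assume that $\sigma_1,\dots,\sigma_m$ are simple and
lie in $[7,9]$, that $\sigma_{m+1}\leq1$, and that
\[
 \beta_j\in\R\setminus\{0\},\qquad q_j=0\qquad(1\leq j\leq m).
\]
If $R\geq1$ and $\omega_R(v)\leq1$, then
\[
 (5/3)^m\leq CR\,(1+\norm v_W)^2(1+\norm v_2)^2 .
\]
\end{lemma}

\begin{proof}
Since $v\in H^2$, the operator $H$ is bounded from $L^2_+$ to $H^1\subset W$.
For $a\in\{1,i\}$, and $z\in\C$ with $z^2$ outside the spectrum of $H^2$, put
\[
 \varphi_a(z)=(z^2-H^2)^{-1}w_a,\qquad w_a=z\bar av+aHv,\qquad
 \Psi_a=a+\varphi_a .
\]
The identity
\begin{equation}\label{eq:phi}
 z^2\varphi_a=w_a+H^2\varphi_a
\end{equation}
shows that $\varphi_a$ is a meromorphic $W$-valued function of $z\neq0$.  Let
$J_a(z)$ be the value of $\Psi_a$ at $x=0$.  For real $z$ we have
$w_a=(z+H)(\bar av)$, and hence
\begin{equation}\label{eq:real}
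 (z-H)\varphi_a=\bar av .
\end{equation}

\emph{Step 1: a Wronskian identity.}  Let $z$ be real.  Equation
\eqref{eq:real} says that $z\varphi_a=\Pi(v\overline{\Psi_a})$, so that
$v\overline{\Psi_a}-z\Psi_a\in-za+L^2_-$.  Multiply by
$\overline{\Psi_b}\in\bar b+L^2_-\cap L^\infty$, exchange $a$ and $b$, and
subtract.  We find that $\Im(\Psi_a\overline{\Psi_b})-\Im(a\bar b)$ belongs to
$L^2_-$.  This function is real and continuous, so it vanishes identically.  In
particular,
\begin{equation}\label{eq:wronskian}
 1=\Im\bigl(J_i(10)\overline{J_1(10)}\bigr)\leq|J_i(10)|\,|J_1(10)| .
\end{equation}

\emph{Step 2: $J_i$ vanishes at $\sigma_1,\dots,\sigma_m$.}  Put
$\kappa=\beta_j/\sqrt{2\pi}\in\R\setminus\{0\}$.  By \eqref{eq:basic},
$-iv=\kappa^{-1}(\sigma_j-H)X\psi_j$.  For real $z\neq\sigma_j$ close to
$\sigma_j$, it follows that
\[
 \varphi_i(z)=\kappa^{-1}(z-H)^{-1}(\sigma_j-H)X\psi_j .
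\]
The condition $q_j=0$ means that $X\psi_j$ is orthogonal, for $(\cdot,\cdot)$,
to $\ker(\sigma_j-H)=\R\psi_j$.  Hence $\varphi_i(z)\to\kappa^{-1}X\psi_j$ in
$L^2$ as $z\to\sigma_j$, and also in $W$ by \eqref{eq:real}.  By \eqref{eq:X1},
the limit of $\Psi_i$ is $\kappa^{-1}x\psi_j$, which vanishes at $x=0$.  Thus
the singularity of $J_i$ at $\sigma_j$ is removable, and $J_i(\sigma_j)=0$.

\emph{Step 3: an upper bound.}  Put
$\Lambda=\sqrt R\,(1+\norm v_W)(1+\norm v_2)$.  Splitting the integral
\eqref{eq:kernel} at $\zeta=R$ and using $\omega_R(v)\leq1$ gives
\begin{equation}\label{eq:HW}
 \norm{Hh}_W\leq\sqrt R\,\norm v_W\norm h_2+\norm h_W .
\end{equation}
Suppose that $|z-8|=6$ or $z=10$.  Then $2\leq|z|\leq14$ and
$\norm{(z^2-H^2)^{-1}}\leq1$, so
$\norm{\varphi_a}_2+\norm{H\varphi_a}_2\leq C\norm v_2$.  By \eqref{eq:HW},
\[
 \norm{w_a}_W\leq C\Lambda,\qquad
 \norm{H^2\varphi_a}_W\leq C\Lambda+\norm{\varphi_a}_W .
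\]
Since $|z|^2\geq4$, identity \eqref{eq:phi} yields $|J_a(z)|\leq C\Lambda$.

By Step 2, the function $J_i(z)/\prod_{j\leq m}(z-\sigma_j)$ is holomorphic
near the disc $|z-8|\leq6$.  On the boundary $|z-\sigma_j|\geq5$, whereas
$|10-\sigma_j|\leq3$.  The maximum principle gives
$|J_i(10)|\leq C\Lambda(3/5)^m$.  Now \eqref{eq:wronskian} implies
$1\leq C\Lambda^2(3/5)^m$.
\end{proof}

\subsection{Separated multi-solitons}

We need smooth functions with prescribed coordinates.  The point of the next
lemma is the uniformity of the bounds in $m$.  From now on,
\[
 \sigma_j^0=9-j/m\qquad(1\leq j\leq m).
\]

\begin{lemma}[Smooth data with prescribed coordinates]\label{lem:data}
There is an absolute constant $K\geq1$ with the following property.  Let
$\beta\in\C^m$ and $q\in\R^m$ satisfy
\[
 \tfrac19\leq|\beta_j|\leq\tfrac14,\qquad|q_j-q_k|\geq Km/2\quad(j\neq k).
\]
Then there is $v\in Y_+\cap H^\infty$ such that $H_v$ has rank $m$ and has
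coordinates $(\sigma_j^0,\beta_j,q_j)$ for suitable eigenvectors $\psi_j$.
Moreover,
\begin{equation}\label{eq:data}
 \norm v_{H^k}\leq C_k\sqrt m\qquad(k\in\N).
\end{equation}
The functions $v\in Y_+$ and $\psi_j\in L^2_+$ depend continuously on
$(\beta,q)$.
\end{lemma}

\begin{proof}
Regard $\beta$ as a column vector.  Let
$\Sigma=\operatorname{diag}(\sigma^0_j)$, $\Delta=\operatorname{diag}(q_j)$, and
\[
 A=-i\Delta+E,\qquad
 E_{jk}=-\sigma_j^0\left(\frac{\Re(\bar\beta_j\beta_k)}{\sigma_j^0+\sigma_k^0}
 +i\,\frac{\Im(\bar\beta_j\beta_k)}{\sigma_j^0-\sigma_k^0}\right),
\]
where the second fraction is omitted if $j=k$.  A direct computation gives
\begin{equation}\label{eq:lyap}
 A+A^*=-\bar\beta\beta^{\mathsf t},\qquad A\Sigma=\Sigma A^{\mathsf t}.
\end{equation}
The matrix $(1/(j-k))_{j\neq k}$ has norm at most $\pi$ by Hilbert's
inequality, so $\norm E\leq Cm$.  Define the row vector
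$\mathbf e(\xi)=\beta^{\mathsf t}e^{\xi A}$.  By \eqref{eq:lyap},
\begin{equation}\label{eq:dissip}
 \frac{\mathrm d}{\mathrm d\xi}|e^{\xi A}w|^2=-|\mathbf e(\xi)w|^2,
 \qquad w\in\C^m .
\end{equation}
In particular, $\norm{e^{\xi A}}\leq1$ for $\xi\geq0$.

We first show that $e^{\xi A}$ decays at a rate independent of $m$.  The
Montgomery--Vaughan inequality \cite{MV} states that, for real numbers $q_j$
at mutual distance at least $d$,
\[
 \left|\int_0^L\Bigl|\sum_ja_je^{-iq_j\xi}\Bigr|^2\dd\xi-L\sum_j|a_j|^2\right|
 \leq\frac{2\pi}d\sum_j|a_j|^2 .
\]
Take $d=Km/2$ and $L=4\pi/d$.  Then
\[
 \tfrac1{13}\sqrt L\,|w|\leq
 \norm{\beta^{\mathsf t}e^{-i\xi\Delta}w}_{L^2(0,L)}\leq\sqrt L\,|w| .
\]
Insert Duhamel's formula
$e^{\xi A}=e^{-i\xi\Delta}+\int_0^\xi e^{-i(\xi-\zeta)\Delta}Ee^{\zeta A}\dd\zeta$
and use Minkowski's inequality.  This gives
\[
 \norm{\mathbf e(\xi)w}_{L^2(0,L)}\geq
 \bigl(\tfrac1{13}-L\norm E\bigr)\sqrt L\,|w| .
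\]
Since $L\norm E\leq C/K$, we can fix $K$ so that $L\leq1$ and the right-hand
side is at least $\sqrt L\,|w|/20$.  By \eqref{eq:dissip},
$\norm{e^{LA}}^2\leq1-L/400$.  Iteration yields
\begin{equation}\label{eq:decay}
 \norm{e^{\xi A}}^2\leq2e^{-\xi/400},\qquad\xi\geq0 .
\end{equation}

Integrating \eqref{eq:dissip} over $(0,\infty)$ now shows that the components
$\mathbf e_j$ are orthonormal in $L^2(0,\infty)$.  Define $v,\psi_j\in L^2_+$ by
\[
 \widehat v(\xi)=\sqrt{2\pi}\,\mathbf e(\xi)\Sigma\beta,\qquad
 \widehat{\psi_j}(\xi)=\mathbf e_j(\xi)\qquad(\xi>0).
\]
The second identity in \eqref{eq:lyap} gives
$\widehat v(\xi+\zeta)=\sqrt{2\pi}\sum_j\sigma_j^0\mathbf e_j(\xi)\mathbf e_j(\zeta)$.
By \eqref{eq:kernel}, $H_v$ has rank $m$ and $H_v\psi_j=\sigma_j^0\psi_j$.
Furthermore $\widehat{\psi_j}(0)=\beta_j$, and $\mathbf e'=\mathbf eA$ gives
$(X\psi_j,\psi_j)=\Re(iA_{jj})=q_j$.  Finally,
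\[
 \int_\xi^\infty|\widehat v|^2=2\pi|e^{\xi A}\Sigma\beta|^2\leq Cme^{-\xi/400},
\]
which implies \eqref{eq:data}.  Membership in $Y_+$ and continuity in
$(\beta,q)$ follow from \eqref{eq:decay} and dominated convergence.
\end{proof}

\section{The collision construction}\label{sec:construction}

\subsection{Colliding packets}

For $\eta>0$, the function $U(t,x)=\sqrt\eta\,u(\eta t,x-t)$ solves
\eqref{eq:hw} if and only if
\begin{equation}\label{eq:rescaled}
 i\partial_tu=2\eta^{-1}|D|u_-+\mu|u|^2u,\qquad u_-=(I-\Pi)u .
\end{equation}
Conservation of energy and momentum for $U$ shows that
\begin{equation}\label{eq:energy}
 \eta^{-1}\norm{u_-}_{\dot H^{1/2}}^2+\frac\mu4\norm u_4^4
\end{equation}
is conserved.  If $\eta\norm{u(0)}_2^2\leq\half\norm Q_2^2$, then $u$ is global,
and \eqref{eq:GN} with the conservation of the energy of $U$ gives
\begin{equation}\label{eq:apriori}
 \norm{u(t)}_2=\norm{u(0)}_2,\qquad
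 \norm{u(t)}_{\dot H^{1/2}}^2\leq3\norm{u(0)}_{\dot H^{1/2}}^2 .
\end{equation}

The projection $\Pi$, complex conjugation, and multiplication by an $H^1$
function are bounded on $Y$.  The linear part of \eqref{eq:rescaled} generates
a strongly continuous group on $Y$.  By Duhamel's formula and Gronwall's
inequality, these global solutions stay in $Y$ if they start there, and depend
continuously on their data in $Y$.  The function $v=\Pi u$ is then $C^1$ in
time with values in $Y_+$, and
\begin{equation}\label{eq:v}
 i\partial_tv=\mu\Pi(|v|^2v+G),\qquad G=|u|^2u-|v|^2v .
\end{equation}

\begin{proposition}[Exponentially high frequencies]\label{prop:collision}
There are absolute constants $\delta\in(0,1)$ and $m_0$ with the following
property.  For $m\geq m_0$, set
\[
 \tc=Km^2,\qquad\eta=\delta m^{-10},\qquad R=e^{m/2}.
\]
For either sign, \eqref{eq:rescaled} has a global solution with
$\norm{u(0)}_{H^k}\leq C_k\sqrt m$ for all $k\in\N$, and with
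$\omega_R(u(t_*))>\eta$ for some $t_*\in[0,\tc]$.
\end{proposition}

\begin{proof}
The constants $C$ below are independent of $\delta$ and $m$.  We choose
$\delta$ small and then $m_0$ large.  Put $w_j=1+j/m$, and let $p=(\theta,y)$
range over the box
\[
 \mathcal P=[-50\tc,50\tc]^m\times\Bigl[-\frac\tc{4m},\frac\tc{4m}\Bigr]^m .
\]
Apply Lemma~\ref{lem:data} with
\[
 \beta_j=e^{i\theta_j}\sqrt{w_j}/\sigma_j^0,\qquad q_j=y_j-\mu\tc w_j .
\]
Its hypotheses hold because $|q_j-q_k|\geq\tc/(2m)=Km/2$ for $j\neq k$.  Let
$u=u(t;p)$ solve \eqref{eq:rescaled} with the resulting datum, so that
$u_-(0)=0$.  By \eqref{eq:data} and \eqref{eq:apriori}, $u$ is global and
\begin{equation}\label{eq:Cm}
 \norm{u(t)}_2^2+\norm{u(t)}_{\dot H^{1/2}}^2\leq Cm\qquad(t\in\R).
\end{equation}
Suppose, for a contradiction, that
\begin{equation}\label{eq:contra}
 \omega_R(u(t;p))\leq\eta\qquad\text{for all }p\in\mathcal P
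 \text{ and }t\in[0,\tc].
\end{equation}
Then \eqref{eq:split} gives $\norm v_W\leq\norm u_W\leq Cm$ on $[0,\tc]$.

Fix $p$, and let $\sigma_j(t)$, $\beta_j(t)$, $q_j(t)$ be the coordinates of
$v(t)$.  Let $[0,t_0]\subset[0,\tc]$ be the largest interval on which
\begin{equation}\label{eq:boot}
 \max_{j\leq m+1}|\sigma_j(t)-\sigma_j(0)|\leq\frac1{4m},\qquad
 \max_{j\leq m}|\beta_j(t)|\leq1,\qquad\norm{u_-(t)}_W\leq1 .
\end{equation}
Recall that $\sigma_{m+1}(0)=0$.  On this interval $\sigma_{m+1}\leq1$, while
$\sigma_1,\dots,\sigma_m$ lie in $[7,9]$ and satisfy
$|\sigma_j-\sigma_k|\geq|j-k|/(2m)$.

\emph{Step 1: the negative frequencies.}  Nehari's theorem gives
$\norm v_{\mathrm{BMO}}\leq C\norm{H_v}\leq C$; see \cite[Chapter~1]{Peller}.
The Fefferman--Stein theorem on the sharp maximal function \cite{FS} gives
$\norm v_l^l\leq C\norm v_2^2\norm v_{\mathrm{BMO}}^{l-2}$ for $l=3,4,6$.  Since
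$\norm{u_-}_\infty\leq1$, we obtain
\[
 \norm v_l^l+\norm{u_-}_l^l\leq Cm\qquad(l=3,4,6).
\]
Let $\nu=\sup_{[0,t_0]}\norm{u_-}_W$.  The pointwise bound
$|G|\leq C(|v|^2+|u_-|^2)|u_-|$ implies
\begin{equation}\label{eq:G}
 \norm G_\infty\leq Cm^2\nu,\qquad\norm G_2\leq C\sqrt m\,\nu .
\end{equation}
The unforced Szeg\H{o} flow conserves the $L^4$ norm.  More precisely,
\eqref{eq:v} gives
\[
 \Bigl|\frac{\mathrm d}{\mathrm dt}\norm v_4^4\Bigr|
 =4\bigl|(\Pi(|v|^2v),i\Pi G)\bigr|\leq4\norm v_6^3\norm G_2\leq Cm\nu .
\]
Also $\bigl|\norm u_4^4-\norm v_4^4\bigr|\leq Cm\nu$.  Since $u(0)=v(0)$, the
conservation of \eqref{eq:energy} yields
$\norm{u_-}_{\dot H^{1/2}}^2\leq C\eta\tc m\nu$.

Apply \eqref{eq:split} to $u_-$.  Its first term is at most $\eta$ for large
$m$, and its last term is at most $\eta$ by \eqref{eq:contra}.  Hence
$\nu\leq2\eta+C(\eta\tc m^2\nu)^{1/2}$.  Together with \eqref{eq:G}, this gives
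\begin{equation}\label{eq:small}
 \nu\leq C\eta\tc m^2\leq C\delta m^{-6},\qquad
 \norm G_\infty+\norm G_2\leq C\delta m^{-4}.
\end{equation}

\emph{Step 2: the coordinates.}  Fix $j\leq m$, and let $\Res_j$, $\rho_j$,
$\gamma_j$ be the quantities in Lemma~\ref{lem:forced}.  The spectral gaps give
$\norm{\Res_j}\leq2m$.  For $|a|=1$ and $k\leq m$, we have
$|(av,\psi_k)|\leq C$ by \eqref{eq:basic} and \eqref{eq:boot}.  On the real
orthogonal complement of $\psi_1,\dots,\psi_m$, the spectrum of $H$ lies in
$[-9,1]$.  Therefore
\[
 \rho_j^2\leq C\sum_{k\leq m,\ k\neq j}\frac{m^2}{(j-k)^2}+\norm v_2^2\leq Cm^2 .
\]
Lemma~\ref{lem:forced} and \eqref{eq:small} now give
\[
 |\gamma_j|\leq C\delta m^{-3},\qquad
 \bigl|\dot q_j-\mu\sigma_j^2|\beta_j|^2\bigr|\leq C\delta m^{-2}.
\]
Since $t_0\leq Km^2$, we also obtain, for $0\leq t\leq t_0$,
\[
 \sup_{k\geq1}|\sigma_k(t)-\sigma_k(0)|\leq C\delta m^{-2},\qquad
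 \bigl||\beta_j(t)|-|\beta_j(0)|\bigr|\leq C\delta m^{-1}.
\]
For small $\delta$, all three inequalities in \eqref{eq:boot} are improved.
Thus $t_0=\tc$.

Because $\sigma_j(0)^2|\beta_j(0)|^2=w_j$, these bounds imply
$|\dot q_j-\mu w_j|\leq C\delta/m$.  They also imply $|\beta_j|\geq1/10$.  Let
$\theta_j(t)$ be the continuous argument of $\beta_j(t)$ with
$\theta_j(0)=\theta_j$.  By \eqref{eq:beta},
$|\dot\theta_j|\leq\frac{81}2+10|\gamma_j|\leq50$.  If $\delta$ is small enough,
we conclude that
\begin{equation}\label{eq:box}
 |\theta_j(\tc)-\theta_j|\leq50\tc,\qquad|q_j(\tc)-y_j|\leq\frac\tc{4m}.
\end{equation}

\emph{Step 3: exact alignment.}  The map $(t,p)\mapsto v(t;p)$ is continuous
into $Y_+$, and the first $m$ singular values stay simple.  The eigenvectors,
continued in $t$ from those of Lemma~\ref{lem:data}, are therefore jointly
continuous in $(t,p)$ with values in $L^2_+$, and hence in $\Dom$.  So are
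$\beta_j$ and $q_j$, and so is the continuous argument of $\beta_j$.  Thus
\[
 \mathcal F(p)=\bigl((\theta_j(\tc))_{j\leq m},(q_j(\tc))_{j\leq m}\bigr)
\]
is continuous on $\mathcal P$.  By \eqref{eq:box}, $p\mapsto p-\mathcal F(p)$
maps $\mathcal P$ into itself.  Brouwer's theorem provides $p$ with
$\mathcal F(p)=0$.

For this $p$, we have $\beta_j(\tc)>0$ and $q_j(\tc)=0$ for all $j\leq m$.
Lemma~\ref{lem:criterion}, applied to $v(\tc)$, gives
\[
 (5/3)^m\leq Cm^3e^{m/2}.
\]
This is false for large $m$, since $e^{1/2}<5/3$.  Hence \eqref{eq:contra}
fails, and the proposition follows.
\end{proof}

We next return to \eqref{eq:hw}.  Scaling moves the event to a prescribed time,
and the norm remains large on a short window.

\begin{proposition}[Packets with a prescribed window]\label{prop:packet}
There are absolute constants $c_*,c_1>0$ such that, for either sign and every
sufficiently large $T$, there is $g_T\in\X^\mu_\infty$ with
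\begin{equation}\label{eq:packet-small}
 \norm{g_T}_{H^k}\leq C_kT^{-3/8}\qquad(k\in\N)
\end{equation}
and with the following property.  For every $s>\half$, if $T$ exceeds a
threshold depending only on $s$, then
\begin{equation}\label{eq:packet-large}
 \norm{\flow tg_T}_{H^s}\geq\exp\bigl(c_*(s-\half)T^{1/12}\bigr)
 \qquad\text{for }T\leq t\leq T+c_1T^{2/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $m$ be the largest integer with $2K\delta^{-1}m^{12}\leq T$.  Then $m$ is
comparable to $T^{1/12}$, and $\eta T\geq2\tc$.  Take $u$ and $t_*$ from
Proposition~\ref{prop:collision}.

Put $\alpha=s-\half$.  By \eqref{eq:tail},
$\norm{u(t_*)}_{H^s}\geq\sqrt\alpha\,\eta e^{\alpha m/2}\geq e^{\alpha m/3}$
when $m$ is large in terms of $s$.  At any time at which
$\norm u_{H^s}\leq e^{\alpha m/3}$, inequality \eqref{eq:tail} gives
$\omega_R(u)\leq1$.  At such a time $\norm u_\infty\leq Cm$, by
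\eqref{eq:split} and \eqref{eq:Cm}.  The tame estimate
$\norm{|u|^2u}_{H^s}\leq C_s\norm u_\infty^2\norm u_{H^s}$ then shows that
\[
 \Bigl|\frac{\mathrm d}{\mathrm dt}\log\norm u_{H^s}\Bigr|\leq C_sm^2 .
\]
It follows that, for $m$ large in terms of $s$,
\begin{equation}\label{eq:window}
 \norm{u(t)}_{H^s}\geq e^{\alpha m/3-2C_s}\geq e^{\alpha m/4}
 \qquad\text{for }t_*\leq t\leq t_*+2m^{-2}.
\end{equation}

Set $t_1=t_*+m^{-2}\in[m^{-2},2\tc]$, and define
\[
 \lambda=\frac{t_1}{\eta T}\in[T^{-1},1],\qquad
 g_T=S_\lambda\bigl(\sqrt\eta\,u(0)\bigr).
\]
These choices do not depend on $s$.  For $\lambda\leq1$ we have
$\lambda^s\norm h_{H^s}\leq\norm{S_\lambda h}_{H^s}\leq\norm h_{H^s}$.  Hence
$\norm{g_T}_{H^k}\leq C_k\sqrt{\eta m}\leq C_km^{-9/2}$, which is
\eqref{eq:packet-small}.  By \eqref{eq:scale},
\[
 \norm{\flow tg_T}_{H^s}\geq T^{-s}\sqrt\eta\,\norm{u(t_1t/T)}_{H^s}.
\]
If $T\leq t\leq T+T/(2\tc m^2)$, then $t_1t/T$ lies in the interval in
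\eqref{eq:window}.  The right-hand side is then at least $e^{\alpha m/5}$ for
large $m$.  Since $T/(2\tc m^2)\geq c_1T^{2/3}$ and $m/5\geq c_*T^{1/12}$ for
suitable absolute constants, \eqref{eq:packet-large} follows.
\end{proof}

\subsection{Gluing the packets and proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Put $T_n=n^{11/4}$, and write $g_n$ for the packet $g_{T_n}$.  This choice has
two consequences.  First, $\norm{g_n}_{H^k}\leq C_kn^{-33/32}$ is summable for
every $k$.  Second, for large $n$,
\[
 T_{n+1}-T_n\leq Cn^{7/4}\leq c_1n^{11/6}=c_1T_n^{2/3},
\]
so the window of $g_n$ contains $[T_n,T_{n+1}]$.

Let $f\in\X^\mu_\infty$, $k\in\N$, and $\eps>0$.  In the focusing case we may
assume $\eps<\norm Q_2-\norm f_2$.  Choose $n_0$ large, so that
$\sum_{n\geq n_0}\norm{g_n}_{H^k}<\eps$.  Starting from $F_{n_0-1}=f$, define
$F_n=F_{n-1}+\tau_{y_n}g_n$.  By Lemma~\ref{lem:decouple}, we can choose $y_n$
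so that
\begin{equation}\label{eq:stage}
 \norm{\flow tF_n}_{H^s}\geq
 \max\{\norm{\flow tF_{n-1}}_{H^s},\norm{\flow tg_n}_{H^s}\}-2^{-n}
\end{equation}
for $0\leq t\leq T_{n+1}$ and $0\leq s\leq n$.  The sequence $F_n$ converges in
$H^\infty$ to some $F\in\X^\mu_\infty$ with $\norm{F-f}_{H^k}<\eps$.

Fix $s>\half$, let $n$ be large in terms of $s$, and let $t\in[T_n,T_{n+1}]$.
Use \eqref{eq:stage} at stage $n$ and at every later stage, and pass to the
limit by continuity of $\flow t$.  With \eqref{eq:packet-large}, this gives
\[
 \norm{\flow tF}_{H^s}\geq\norm{\flow tg_n}_{H^s}-2^{1-n}
 \geq\exp\bigl(c_*(s-\half)T_n^{1/12}\bigr)-2^{1-n}.
\]
Since $T_{n+1}/T_n\to1$, the datum $F$ satisfies \eqref{eq:main}.  The last
assertion follows because $\X^\mu_\infty$ is dense in $\X^\mu_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The norm $\norm\cdot_{H^s}$ increases with $s$, so it is enough to impose the
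condition for rational $s\in(\half,r]$.  The set in the theorem is therefore
the intersection, over these $s$ and over $N\in\N$, of the open sets
\[
 \bigcup_{t>N}\Bigl\{f\in\X^\mu_r:\ \norm{\flow tf}_{H^s}>
 \exp\Bigl(\bigl(c_*(s-\half)-\tfrac1N\bigr)t^{1/12}\Bigr)\Bigr\}.
\]
It is thus a $G_\delta$ set, and it is dense by Theorem~\ref{thm:limit}.
\end{proof}

\begin{remark}\label{rem:finite}
For finite $r$, the packets need only be small in $H^r$, and the generic
exponent improves.  Let $0<\vartheta<2r/(24r-9)$, and take
$m=\lfloor T^\vartheta\rfloor$ in the proof of Proposition~\ref{prop:packet}.
Then $T^{-1}\leq\lambda\leq Cm^{12-1/\vartheta}$, where
$12-1/\vartheta<9/(2r)$.  Consequently
$\norm{g_T}_{H^r}\leq C_rm^{-9/2}\max\{1,\lambda^r\}\to0$, while still
$\norm{\flow Tg_T}_{H^s}\geq e^{(s-1/2)m/5}$ for large $T$.  By
Lemma~\ref{lem:decouple} and Baire's theorem, a generic $f\in\X^\mu_r$
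satisfies
\[
 \limsup_{t\to\infty}\,t^{-\vartheta}\log\norm{\flow tf}_{H^s}=\infty
 \qquad\Bigl(\half<s\leq r,\quad\vartheta<\frac{2r}{24r-9}\Bigr).
\]
The bound on $\vartheta$ tends to $1/3$ as $r\downarrow\half$.
\end{remark}

\end{document}
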